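# Zero-Knowledge PCPs against a Constant Fraction of the Proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct constant-query PCPs for NP that remain perfectly zero knowledge when a malicious verifier adaptively reads a $(1/2-\varepsilon)$ fraction of a binary proof. Over an alphabet of constant size, the verifier may read a $(1-\varepsilon)$ fraction. The best fraction previously known for constant-query PCPs was inverse polylogarithmic in the proof length.

The construction iterates Alon–Edmonds–Luby amplification in the form used for quantum codes, where distance is measured between cosets. Each iteration improves soundness and privacy together, by reducing modulo local cosets and passing the few remaining blocks to the outer system. Laying the system out on a left-right Cayley graph keeps the checks local throughout.

## 1 Introduction

The PCP theorem says that every NP statement has a proof that can be checked by reading a constant number of bits. Zero-knowledge PCPs, introduced by Kilian, Petrank and Tardos [KPT97], also require that a verifier who reads many more bits learns nothing beyond the truth of the statement. Gur, O'Connor and Spooner [GOS25] obtained them with a constant number of non-adaptive queries and perfect zero knowledge, for any polynomial bound $b$ on the number of malicious queries.

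The bound $b$ must be less than the proof length $N$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$, since a simulator for the whole proof would decide the language. The natural measure of privacy is therefore the fraction $b/N$.

**How much of a proof can be revealed?** For relations in $\mathrm{NTIME}(T)$, the length has improved from $\mathrm{poly}(T,b)$ [GOS25] to $\tilde O(T+b^2)$ [ZOGS26]. Park and Fan [PF26] recently reached $(T+b)\,\mathrm{polylog}(T+b)$, which gives $b/N=1/\mathrm{polylog}\,N$.

The standard tools for closing the remaining gap work against each other. Gap amplification makes each symbol depend on many earlier ones, which harms privacy. Secret sharing restores privacy but increases the number of queries.

### 1.1 Our Results

We show that a constant fraction of the proof can be revealed, and that this fraction can be large.

**Theorem 1.1** (Informal version of Theorem 7.3). *For every $\varepsilon>0$, every NP relation and every sufficiently large polynomial $N$, there is a binary PCP of length $N$ such that:*

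1. *The verifier makes $O_\varepsilon(1)$ non-adaptive queries, with perfect completeness and soundness error $1/2$.*
2. *The proof is perfectly zero knowledge against $(1/2-\varepsilon)N$ adaptive queries, with a simulator running in strict polynomial time.*

*Over an alphabet of size $O_\varepsilon(1)$, the bound in (2) improves to $(1-\varepsilon)N$.*

The proof assumes neither the PCP theorem nor any earlier zero-knowledge PCP. It comes from a general amplification theorem, which can also be applied to the PCP of [PF26].

**Theorem 1.2** (Informal version of Corollary 7.5). *For every $\varepsilon>0$ and polynomial $b$, every relation in $\mathrm{NTIME}(T)$ has a binary $O_\varepsilon(1)$-query PCP of length $(2+\varepsilon)b+T\,\mathrm{polylog}\,T$ that is perfectly zero knowledge against $b$ queries. The prover and simulator run in expected polynomial time.*

### 1.2 Technical Overview

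A linear secret sharing scheme leaks on a set of positions exactly when that set supports a dual word representing a nontrivial coset. Privacy is thus one of the two distances of a quantum CSS code.

Bergamaschi, Jeronimo, Mittal, Srivastava and Tulsiani [BJMST24] analyze this distance for codes built by Alon–Edmonds–Luby (AEL) amplification [AEL95, BGG22]. They split the stabilizer into a local and a global part. Their *partial minimizer* reduces only modulo the local part, after which each inner block is either trivial or has large weight. Expander mixing shows that few blocks have large weight, and the outer decoder handles those blocks.

We apply this division of labor to systems of equations, with an outer simulator in place of the outer decoder. Any set of queried variables or violated checks has a *shadow* in the outer system, consisting of the blocks that cannot be cleaned locally. The same bound on shadows gives both privacy and soundness. Two obstacles arise when we try to iterate.

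- **Locality.** AEL replaces each symbol by about $k$ shares and folds shares of different symbols into one large symbol. To return to a fixed alphabet, we encode each large symbol with a tensor Reed–Solomon code of side length $m\approx k^{1/u}$. The losses are $m^{O(1)}$, while mixing gains $m^{\Omega(u)}$. This requires each large symbol to interact with only $m^{O(1)}$ others. We arrange this by sending the shares of a node at a group element $g$ to elements $aga'$. Every wire then moves on one side only, and the other side keeps the shares mixed.
- **Repetition.** The output must again be laid out on a Cayley graph with boundedly many generators, although each iteration needs new generators for its new wires. We use a group with property (T) and a large center. In it, the generators of each iteration are short words in those of the next.

### 1.3 Related work

**Zero-knowledge PCPs.** The closest result is [PF26]. As reported there, Bafna and Vyas [BV26] obtain privacy against $\Omega(N/\log N)$ queries, with polynomially many honest queries and no efficient simulator. MPC-in-the-head [IKOS07] tolerates a constant fraction of the parties' views, but each view is a long string. Zero-knowledge locally testable codes [ISVW13] concern membership in a code rather than NP statements.

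**Ideas used from elsewhere.** The iteration follows Dinur's proof of the PCP theorem [Din07]. Committees and packed sharing go back to [Bra87, FY92]. Gap amplification by routing appears in [BMV25], and is combined with secret-shared committees in [BNZ26].

Our inner code and the proof of its hiding property are those of Breuckmann, Golowich and Vazirani [BGV26]. Lazy sampling of linear codes is used in [BCFGRS17, PF26]. Commuting left and right actions come from [DELLM22, PK22], and our group is a variant of those in [Cor07].

**Discussion and Open Problems.** We do not know whether perfect zero knowledge is possible beyond one half of a binary proof. The constants in our construction are enormous.

**Outline.** Sections 3 and 4 define and analyze concatenation. Section 5 introduces the groups, and Section 6 proves one step of amplification. Section 7 iterates this step and derives the PCPs.

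## 2 Preliminaries

All fields have characteristic two, so field elements can be sampled exactly from fair coins.

### 2.1 Zero-knowledge PCPs

A PCP for an NP relation consists of a randomized polynomial-time prover and a non-adaptive polynomial-time verifier that uses logarithmically many coins. Honest proofs are always accepted. If the instance has no witness, every string is accepted with probability at most $1/2$.

The PCP is *perfectly zero knowledge against $b$ queries* if a polynomial-time simulator, given only the instance, can answer any $b$ adaptively chosen queries. For every witness, the answers must have exactly the distribution they have on the honest proof.

### 2.2 Systems and reductions

A *system* $\Sigma$ over $\mathbb F$ consists of variables and *checks*. A check is a polynomial of degree at most two, and it is satisfied when it vanishes. Variables and checks are the *nodes* of a bipartite incidence graph. The *degree* of $\Sigma$ is the maximum degree of this graph.

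**Definition 2.1** (Reduction). A reduction from $\Sigma$ to $\Sigma'$ consists of a randomized encoder $\mathrm{Enc}$ and a monotone map $\mathrm{sh}$, the *shadow*, from sets of nodes of $\Sigma'$ to sets of nodes of $\Sigma$. It must have three properties.

- *Completeness.* $\mathrm{Enc}$ maps satisfying assignments to satisfying assignments.
- *Soundness.* If some assignment to $\Sigma'$ violates only checks in $B'$, then some assignment to $\Sigma$ violates only checks in $\mathrm{sh}(B')$.
- *Privacy.* Given oracle access to a satisfying assignment $x$, a simulator answers adaptive queries exactly as $\mathrm{Enc}(x)$ would. If its queries so far form the set $B'$, it has read $x$ only on $\mathrm{sh}(B')$.

The encoder and simulator must run in time polynomial in the sizes of the systems.

Reductions compose, and so do their shadows. Each simulator stores its answers and is asked about each variable at most once, so running times add.

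**Lemma 2.2** (Rewriting). *Suppose $\Sigma'$ arises from $\Sigma$ by adding variables one at a time, each with a check that defines it in terms of earlier variables. Suppose each old check is rewritten so that substituting the definitions recovers it. Then there is a reduction in which the shadow of a set is the union of the shadows of its nodes, and:*

- *an old node is its own shadow;*
- *the shadow of a new variable consists of the old variables on which it depends;*
- *the shadow of a defining check consists of the old checks whose rewritten form depends on that definition.*

*Proof.* The encoder and simulator evaluate the definitions. For soundness, restrict the assignment to the old variables. An old check holds whenever its rewritten form and all the definitions it uses hold. ∎

We use two cases of this lemma.

- **Subdivision.** Replace an occurrence of a variable in a check by the last of a chain of copies. The shadow of each new node lies in the two ends of the subdivided edge.
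- **Degree reduction.** Give each variable a chain of copies, one for each occurrence in a monomial. Evaluate each check using one variable per monomial and a chain of partial sums. A system of degree $\Delta$ becomes one of degree at most three. Each node is replaced by a group of $\Delta^{O(1)}$ nodes, each with a shadow of size at most $\Delta$. Edges between groups follow old edges.

**Lemma 2.3** (Lazy sampling). *Let $\mathcal Y\subseteq\mathbb F^I$ be a subspace and $A:\mathcal Y\to\mathbb F^{I'}$ a linear map. For $v\in\mathrm{im}A$, let $Y_v$ be uniform on $A^{-1}(v)$. Let $Q$ be an efficiently computable monotone map from subsets of $I$ to subsets of $I'$. Suppose that for every $R\subseteq I$, each element of $\mathrm{im}A$ vanishing on $Q(R)$ has a preimage vanishing on $R$.*

*Then adaptive queries to $Y_v$ can be answered exactly and efficiently while reading $v$ only on $Q(R)$, where $R$ is the set queried so far.*

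*Proof.* If $v$ and $v^*$ agree on $Q(R)$, translating by a preimage of $v-v^*$ that vanishes on $R$ shows that $Y_v|_R$ and $Y_{v^*}|_R$ have the same law.

When a query enlarges $R$, read $v$ on $Q(R)$ and find any $v^*\in\mathrm{im}A$ that agrees with it there. Sample the answer from $Y_{v^*}$ conditioned on the earlier answers. This is the correct conditional law. It is uniform on an affine space, which Gaussian elimination finds. ∎

### 2.3 Expander graphs

For every $\lambda\le1/2$ and every number of vertices, there are explicit regular multigraphs of degree $\lambda^{-O(1)}$ whose normalized second singular value is at most $\lambda$. For vector-valued functions $f,g$ on such a graph, the expander mixing lemma states that

$$\big|\mathbb E_{i\sim i'}\langle f(i),g(i')\rangle-\langle\mathbb Ef,\mathbb Eg\rangle\big|\le\lambda\|f\|_2\|g\|_2 .$$

We also use two routing facts.

- [Ben64] Every permutation of $\mathbb F_2^h$ is an efficiently computable product of $2h-1$ permutations, each of which moves every point by zero or a basis vector.
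- [LR99, Rag88] In a bounded-degree expander on $n$ vertices, take a list of pairs in which each vertex occurs $O(1)$ times. In deterministic polynomial time, the pairs can be joined by paths so that each vertex lies on $O(\log n)$ paths.

## 3 Concatenated Systems

### 3.1 The inner code

Fix powers of two $u\ge2$ and $\ell$, and put
$$d=2\ell,\qquad m=8u\ell,\qquad k=\ell^u .$$
We always take $m$ sufficiently large in terms of $u$. Let $P=\mathbb F_m^u$, so that $|P|=(8u)^uk\le mk$. Let $K\subseteq\mathbb F_m$ be an additive subgroup of size $\ell$. The elements of $J=K^u$ are called *slots*.

Let $\mathbb F=\mathbb F_m(\alpha)$ be the extension of degree $k$, and put $w=(\alpha,\alpha^{\ell},\dots,\alpha^{\ell^{u-1}})$. Let $\mathcal C\subseteq\mathbb F^P$ be the code of polynomials over $\mathbb F$ with individual degrees less than $d$. Its relative distance is at least $(1-d/m)^u\ge3/4$. The secret stored in $f\in\mathcal C$ is
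$$\psi(f)=\big(f(w+j)\big)_{j\in J}.$$

Write $\mathcal C=\ker H$, where $H$ has $m-d$ rows for each axis-parallel line. We label each row by its direction and a point on its line, using distinct labels. The set of rows is then a subset $R\subseteq[u]\times P$.

**Lemma 3.1.** *The inner code has the following properties.*

1. *(Hiding) If $T\subseteq P$ and $|T|<k$, then $\psi$ maps the codewords vanishing on $T$ onto $\mathbb F^J$.*
2. *(Multiplication) For each $\mu\in\mathbb F^J$ there is $\hat\mu\in\mathbb F^P$ such that $\sum_p\hat\mu(p)F(p)=\sum_j\mu(j)F(w+j)$ for all $F$ of individual degrees less than $m$.*
3. *(Testing) There is a monotone map $Q$ from subsets of $R$ to subsets of $P$ such that every $X$ with $\mathrm{supp}(HX)\subseteq R_0$ agrees with a codeword outside $Q(R_0)$. If $|R_0|\le k/m^3$, then $|Q(R_0)|\le m^2|R_0|$.*

*Proof.* For (1), counting dimensions gives a nonzero polynomial $g$ over $\mathbb F_m$, of individual degrees less than $\ell$, that vanishes on $T$. The monomials with these degrees evaluate at $w$ to $1,\alpha,\dots,\alpha^{k-1}$, which are independent over $\mathbb F_m$.

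For $j\in J$, the translate $g(\cdot+j)$ is again a nonzero polynomial over $\mathbb F_m$ with the same degree bounds. Hence $g(w+j)\ne0$. Multiplying $g$ by an interpolating polynomial of individual degrees less than $\ell$ gives a codeword with any prescribed values on $w+J$.

For (2), the values of $F$ on $P$ determine $F$ linearly. Part (3) is proved in Appendix A. ∎

### 3.2 Concatenation

A *blocking* of $\Sigma$ indexes its variables by pairs $(\beta,j)$ and its checks by pairs $(\gamma,j)$, with $j\in J$. Empty slots are filled by unused variables and zero checks.

A *link* is a triple $e=(\gamma,\beta,\rho)$, with $\rho\in J$, such that some check $(\gamma,j)$ involves the variable $(\beta,j+\rho)$. The blocking has *degree $\Delta$* if every block belongs to at most $\Delta$ links.

Write $x_e(j)=x(\beta,j+\rho)$. The check $(\gamma,j)$ then has the form
$$q_{\gamma,j}(x)=\mu_0(j)+\sum_e\mu_e(j)x_e(j)+\sum_{e,e'}\mu_{ee'}(j)x_e(j)x_{e'}(j),$$
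where the sums range over links at $\gamma$. Given words $X_\beta\in\mathbb F^P$, put $X_e(p)=X_\beta(p+\rho)$ and define
$$L_\gamma(X)(p)=\hat\mu_0(p)+\sum_e\hat\mu_e(p)X_e(p)+\sum_{e,e'}\hat\mu_{ee'}(p)X_e(p)X_{e'}(p).$$

Suppose every $X_\beta$ is a codeword, and let $x=\psi(X)$ blockwise. The code is translation invariant and $3(d-1)<m$. So Lemma 3.1(2) gives
$$\langle f,L_\gamma(X)\rangle=\sum_{j\in J}\psi(f)_j\,q_{\gamma,j}(x)\qquad\text{for all }f\in\mathcal C. \tag{1}$$

**Definition 3.2** (Concatenated system). The system $\Sigma\circ\mathcal C$ has variables $X_\beta\in\mathbb F^P$ and $W_\gamma\in\mathbb F^R$, and checks
$$HX_\beta=0,\qquad L_\gamma(X)+H^{\mathsf T}W_\gamma=0 .$$
The *cloud* of $\beta$ consists of $X_\beta$ and its checks of the first kind. The cloud of $\gamma$ consists of $W_\gamma$ and its checks of the second kind.

Each cloud has at most $(u+1)|P|$ nodes, and the new system has degree at most $\Delta+um$.

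The encoder chooses each $X_\beta$ uniformly among the codewords with secret $x_\beta$. If $x$ satisfies $\Sigma$, then (1) gives $L_\gamma(X)\in\mathcal C^\perp=\mathrm{im}H^{\mathsf T}$. The encoder then chooses each $W_\gamma$ uniformly among the solutions of its checks. This establishes completeness.

## 4 Soundness and Privacy Proofs

Put $t=k/(\Delta m^3)$, so that $t+\Delta m^2t<k$. Given a set $B'$ of nodes of $\Sigma\circ\mathcal C$, call a block *heavy* if its cloud contains more than $t$ nodes of $B'$.

**Theorem 4.1.** *There is a reduction from $\Sigma$ to $\Sigma\circ\mathcal C$ in which $\mathrm{sh}(B')$ consists of the nodes of the blocks that are heavy or linked to a heavy block.*

### 4.1 Partial minimizer

As in [BJMST24], we reduce only modulo the local spaces $\mathcal C^\perp$. Here the term $H^{\mathsf T}W_\gamma$ supplies the local change of representative.

*Proof of soundness.* Let $(X,W)$ violate only checks in $B'$. If $\beta$ is not heavy, Lemma 3.1(3) gives a codeword $X^*_\beta$ within distance $m^2t$ of $X_\beta$. If $\beta$ is heavy, put $X^*_\beta=0$. Let $x=\psi(X^*)$.

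Take a check block $\gamma$ outside the shadow. The vector
$$L_\gamma(X^*)+H^{\mathsf T}W_\gamma$$
lies in $L_\gamma(X^*)+\mathcal C^\perp$ and has at most $t+\Delta m^2t<k$ nonzero entries. The left side of (1), for $X^*$, is therefore zero for every $f\in\mathcal C$ that vanishes on these entries. By hiding, $\psi(f)$ is arbitrary among such $f$. Hence $x$ satisfies every check of $\gamma$. ∎

### 4.2 Simulation

*Proof of privacy.* We simulate $W$ with access to $X$, and then $X$ with access to $x$.

Let $R_0\subseteq R$, and suppose $v\in\mathcal C^\perp$ vanishes on $Q(R_0)$. By Lemma 3.1(3), $v$ is orthogonal to every word that satisfies the rows of $H$ outside $R_0$. So $v$ is a linear combination of those rows. Equivalently, $v=H^{\mathsf T}W_0$ for some $W_0$ vanishing on $R_0$.

Lemma 2.3 now answers a set $R_0$ of queries to $W_\gamma$ by reading $L_\gamma(X)$ on $Q(R_0)$. If $\gamma$ is not heavy, this reads at most $m^2t$ entries of $X$ per link.

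By hiding and Lemma 2.3, queries to $X_\beta$ can be answered without reading $x_\beta$ until $k$ entries have been requested. If $\beta$ is outside the shadow, at most $t+\Delta m^2t<k$ entries are requested, directly or through the first stage. ∎

## 5 Additional Preliminaries: Left-Right Cayley Graphs

Fix an integer $r\ge1$. Let $\Gamma$ be the group of matrices over $\mathbb F_2[z]$ of the form
$$\begin{pmatrix}I_r&*&*\\0&M&*\\0&0&I_r\end{pmatrix},\qquad M\in\mathrm{SL}_3(\mathbb F_2[z]).$$
Matrices that differ from the identity only in the top right block are central.

Write $E_{ii'}(f)$ for the elementary matrices in $\Gamma$. Let $S_j$ consist of those with $f\in\{1,z,z^j\}$. These are involutions, $|S_j|=O(r^2)$, and $S_0\subseteq S_j$ generates $\Gamma$.

For $0\le j\le D$, form $G_{D,j}$ by reducing $\Gamma$ modulo $z^D$, and then factoring out the central matrices whose top right entries have degree less than $j$. Thus
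$$|G_{D,j}|=168\cdot2^{(6r+8)D-8+r^2(D-j)}. \tag{2}$$

**Lemma 5.1.** *For $1\le c\le j$, the kernel of $G_{D,j-c}\to G_{D,j}$ is a central copy of $\mathbb F_2^{r^2c}$. It has a basis whose elements, like all elements of $S_j$, are words of length $O(c^2)$ in $S_{j-c}$.*

*Proof.* The basis consists of the $E_{ii'}(z^h)$ in the top right block with $j-c\le h<j$. For any $i,i'$, choose an index $i''\ne i,i'$ in the middle block. Then
$$E_{ii'}(fg)=[E_{ii''}(f),E_{i''i'}(g)].$$
Repeatedly halving the exponent writes $E_{ii'}(z^h)$ as a word of length $O(h^2)$ in $S_0$. One more commutator gives $E_{ii'}(z^{j-c+h})$ for $0\le h\le c$. ∎

**Lemma 5.2** (Expanding words). *The Cayley graphs of the finite quotients of $\Gamma$ with respect to $S_0$ are expanders. Moreover, there is $\xi\in(0,1)$, independent of $r$, with the following property.*

*For all $n\ge n_0(r)$ there are words $a_1,\dots,a_n$ of length $O_r(\log n)$ in $S_0$ such that, on every finite quotient, the operators*
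$$f(g)\mapsto\mathbb E_if(a_ig)\qquad\text{and}\qquad f(g)\mapsto\mathbb E_if(ga_i)$$
*have norm at most $n^{-2\xi}$ on functions of mean zero.*

The proof is in Appendix B.

**Definition 5.3** (Layout). The elements of $G_{D,j}$ are called *sites*. A site $g$ is adjacent to $sg$ and $gs$ for $s\in S_j$. A *layout* of a system places its nodes at sites so that adjacent nodes lie at equal or adjacent sites. Its *load* is the largest number of nodes at one site.

To *route* an edge along a walk, we subdivide it and place one copy, with its defining check, at each step. From now on $m$ is also sufficiently large in terms of $r$.

**Lemma 5.4** (Flattening). *Let a system of degree at most three have a layout on $G_{D,j}$ of load at most $2^{r^2c}$, where $1\le c\le j$. Then some subdivision of it has a layout on $G_{D,j-c}$ of load $O_r(c^4)$.*

*Proof.* Place the nodes of each site at distinct points of the fiber above it. If the ends of an edge were at sites differing by $s\in S_j$, begin its route by multiplying by $s$ on the appropriate side. The rest of the route stays inside one fiber.

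Each point of a fiber starts or ends $O_r(1)$ of these remaining routes. By König's edge-coloring theorem, they split into $O_r(1)$ partial permutations of the fiber. Route these by Beneš's theorem. In total, each point starts $O_r(c)$ steps.

Each step multiplies by one of $O_r(c)$ group elements. Expand these into words of length $O(c^2)$ by Lemma 5.1. Given the element, the side and the position in its word, the current site determines where the step started. Each site is therefore visited $O_r(c^4)$ times. ∎

**Lemma 5.5** (Initial layout). *For $D\ge D_0(r,m)$, every system of degree at most three with at most $|G_{D,D}|$ nodes has a subdivision with a layout of load at most $m$ on $G_{D,j_0}$, where $j_0=D-O_r(\log D)$.*

*Proof.* Place the nodes injectively in $G_{D,D}$ and route the edges in its Cayley expander. The load is $L=O_r(D)$.

While $L>m$, apply Lemma 5.4 with $c=\lceil\log_2L\rceil$. Since $m$ is large, the new load is at most $\sqrt L$. The values of $c$ therefore sum to $O_r(\log D)$. ∎

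## 6 AEL Amplification of Systems

**Theorem 6.1.** *Let $u$ be a sufficiently large absolute constant, and let $m$ be sufficiently large in terms of $u$ and $r$. There are constants $c\ge1$ and $\delta_0>0$ with the following property.*

*Let $\Sigma$ have a layout of load at most $m$ on $G=G_{D,j}$, where $j\ge c$. In polynomial time one can construct a system $\Sigma'$ with a layout of load at most $m$ on $G'=G_{D,j-c}$, and a reduction from $\Sigma$ to $\Sigma'$. Whenever $|B'|\le\delta_0|G'|$,*
$$\frac{|\mathrm{sh}(B')|}{|G|}\le\left(\frac{|G|}{|G'|}\right)^{\xi/2}\frac{|B'|}{|G'|}.$$

*Proof.* Throughout, exponents in $m^{O(1)}$ are absolute. They do not depend on $u$ or $r$, because any function of $u$ and $r$ that arises can be assumed to be at most $m$. In particular, $\Sigma$ has degree at most $m(2|S_j|+1)\le m^2$.

Write points of $P$ as $p=(p_1,p_2)$ with $p_1,p_2\in\mathbb F_m^{u/2}$. Lemma 5.2 with $n=m^{u/2}$ gives words $a(v)$ for $v\in\mathbb F_m^{u/2}$. They have length at most $m$, and their averaging operators have norm at most $\lambda=m^{-\xi u}$.

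**Step 1: Sharing.** Put each node of $\Sigma$ in its own block, at slot $0$, and let $\Sigma_1=\Sigma\circ\mathcal C$ with $\Delta=m^2$.

Give each node of $\Sigma_1$ a distinct *address* $(g,\theta,p)$. Its *origin* $g$ is the site of the outer node, and $p$ is its point of $P$. Its *track* $\theta$ records the index of the outer node within its site, the direction of the row if there is one, and whether the node is a variable or a check. There are $m^{O(1)}$ tracks.

An edge from a variable $(g,\theta,p)$ to a check $(g',\theta',p')$ is of one of two kinds:

- $p'=p$ and $g'\in\{g,sg,gs\}$ for some $s\in S_j$;
- $g'=g$, and $p,p'$ differ in at most one coordinate.

The *type* of the edge records $\theta,\theta'$, the difference $p'-p$, and the multiplier and side taking $g$ to $g'$. There are $m^{O(1)}$ types. An edge is determined by its type, $g$ and $p$.

**Step 2: Spreading.** Move the node $(g,\theta,p)$ to the site $a(p_1)\,g\,a(p_2)$.

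Suppose an edge has $p_2'=p_2$ and $g'=sg$, allowing $s=1$. Its ends now differ by left multiplication by
$$a(p_1')\,s\,a(p_1)^{-1}.$$
This word has length at most $2m+1$ and depends only on the type and $p_1$. Route the edge along it. Every other edge has $p_1'=p_1$ and $g'=gs$, and is routed symmetrically on the right.

Call the resulting system $\Sigma_2$. A new node inherits $g$ and $p$ from the variable end of its edge. Its track records the type, its position on the route, and whether it is a variable or a check. There are still $m^{O(1)}$ tracks, and the points of adjacent nodes differ in at most one coordinate.

The node $(g,\theta,p)$ of $\Sigma_2$ lies at a site of the form
$$A_\theta(p_1)\,g\,A'_\theta(p_2),\qquad\text{where }A_\theta=a\text{ or }A'_\theta=a. \tag{3}$$
Values of $A_\theta$ and $A'_\theta$ not used by any node are chosen arbitrarily.

**Step 3: Folding.** Fix representatives for the cosets of $J$ in $P$. Form a block from the nodes with a given site, a given track, and point in a given coset. The slot of a node is its point minus the representative. By (3), the site, track and point determine the origin, so no slot is used twice.

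Each site has $m^{O(1)}$ blocks. A link at a given block is determined by the other site, the other track and the difference of points. So the blocking has degree $m^{O(1)}$.

Let $\Sigma_3=\Sigma_2\circ\mathcal C$, and place each cloud at the site of its block. This gives a layout on $G$ of load $m^{O(1)}k$, and $\Sigma_3$ has degree $m^{O(1)}$.

**Step 4: Flattening.** Apply degree reduction, keeping each group of nodes at its old site. The load is at most some fixed $M=m^{O(1)}k$. Let $c$ be least with $2^{r^2c}\ge M$, so that
$$|G'|/|G|=2^{r^2c}\le m^{O(1)}k. \tag{4}$$
Lemma 5.4 gives a system $\Sigma'$ on $G'$ of load $O_r(c^4)$. This is at most $m$ because $c=O(u\log m)$. Each node of $\Sigma'$ has a shadow of size $m^{O(1)}$ in $\Sigma_3$.

**Bounding the shadow.** Let $|B'|=\delta|G'|$. Let $B_3,B_2,B_1,B$ be its successive shadows in $\Sigma_3,\Sigma_2,\Sigma_1,\Sigma$.

By (4), $|B_3|\le m^{O(1)}\delta k|G|$. A heavy cloud of $\Sigma_3$ contains at least $k/m^{O(1)}$ of these nodes. Theorem 4.1 therefore shows that $B_2$ lies on a set $Y$ of sites with density
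$$y\le m^{O(1)}\delta .$$

For each track, define
$$f_\theta(g)=\Pr_{p\in P}\big[A_\theta(p_1)\,g\,A'_\theta(p_2)\in Y\big].$$
Since $p_1$ and $p_2$ are independent, $f_\theta$ is obtained from $\mathbf 1_Y$ by one left and one right averaging operator. Both are contractions that preserve means. By (3), one of them has norm at most $\lambda$ on functions of mean zero. Hence
$$\mathbb E_g\big(f_\theta(g)-y\big)^2\le\lambda^2y. \tag{5}$$

At most $|P|\sum_\theta f_\theta(g)$ nodes of $B_2$ have origin $g$. Each contributes at most two nodes to $B_1$, with origins equal or adjacent to $g$. A heavy cloud of $\Sigma_1$ contains more than $k/m^5\ge|P|/m^6$ nodes of $B_1$. So its origin is equal or adjacent to some $g$ with $f_\theta(g)\ge\tau$ for some $\theta$, where $\tau=m^{-O(1)}$.

Choose $\delta_0$ so that $\delta\le\delta_0$ implies $y\le\tau/2$. By (5), for each track at most $4\lambda^2y|G|/\tau^2$ sites satisfy $f_\theta(g)\ge\tau$. Summing over tracks, neighboring sites, nodes and links gives
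$$|B|/|G|\le m^{\kappa}\lambda^2\delta=m^{\kappa-2\xi u}\delta$$
for an absolute constant $\kappa$. We may assume that $\kappa$ also bounds the exponent in (4).

Take $u\ge\kappa/\xi$. Then $|B|/|G|\le m^{-\xi u}\delta$ and $|G'|/|G|\le m^{2u}$, which proves the theorem. ∎

## 7 Zero-Knowledge PCPs

### 7.1 Putting things together

Fix $u$ as in Theorem 6.1. Then fix $r$ with $(6r+8)/r^2\le\xi/5$, and then fix $m$. This order is legitimate because $\xi$ does not depend on $r$. These parameters, and the field $\mathbb F$, are now absolute constants.

**Theorem 7.1** (Amplification). *There are constants $\delta>0$ and $\kappa'$ with the following property. Let $\Sigma$ have degree at most three and at most $n$ nodes, where $n\ge2$. Let $1\le b\le n$ and*
$$N\ge n\big(2n\log_2 n/b\big)^{\kappa'}.$$
*In time $\mathrm{poly}(N)$ one can construct a bounded-degree system $\Sigma^*$ with $N$ variables and at most $N$ checks, and a reduction from $\Sigma$ to $\Sigma^*$, such that*
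$$|B|\le\delta N\quad\Longrightarrow\quad|\mathrm{sh}(B)|<b .$$

*Proof.* Let $D\ge D_0$ be least such that $|G_{D,D}|\ge n$ and $|G_{D,0}|\ge N$. Apply Lemma 5.5, and write $G_{\rm in}=G_{D,j_0}$. By (2) and the minimality of $D$, one of two cases holds.

- (a) $|G_{D,D}|=O(n)$. Then $|G_{\rm in}|\le n(2\log_2n)^{O(1)}$.
- (b) $|G_{D,0}|=O(N)$. Then $|G_{\rm in}|\le N^{\xi/5}\,\mathrm{polylog}\,N\le N^{\xi/4}$, since $N\ge2^{\kappa'}$ is large.

In both cases $m|G_{\rm in}|\le N$ when $\kappa'$ is large.

Apply Theorem 6.1 repeatedly, for as long as the index $j$ stays nonnegative and $m$ times the group size stays at most $N$. Each step multiplies the group size by the same constant, and $|G_{D,0}|\ge N$. So the final group $G_{\rm out}$ has size $\Theta(N)$. Pad the final system with unused variables, and choose $\delta$ so that $\delta N\le\delta_0|G_{\rm out}|$.

The density of the shadow decreases at every step, so the hypothesis of Theorem 6.1 holds throughout. The initial subdivision at most doubles the shadow. Therefore
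$$|\mathrm{sh}(B)|\le2\delta_0|G_{\rm in}|\left(\frac{|G_{\rm in}|}{|G_{\rm out}|}\right)^{\xi/2}=O\big(|G_{\rm in}|^{1+\xi/2}N^{-\xi/2}\big).$$
For large $\kappa'$, this is less than $b$ in case (a). In case (b) it is $O(N^{-\xi/8})<1$. ∎

### 7.2 From a constant fraction to a large one

A final application of AEL, with no further concatenation of the checks, increases the fraction that can be revealed.

**Lemma 7.2.** *For all $\delta,\varepsilon>0$, strings $x\in\mathbb F^{N_0}$ have an efficient randomized encoding over a constant-size alphabet, of length $N_0$, such that:*

1. *Each entry of $x$ is a fixed function of $O_{\delta,\varepsilon}(1)$ symbols of the encoding.*
2. *Adaptive queries to a $(1-\varepsilon)$ fraction of the encoding can be simulated exactly by reading at most $\delta N_0$ entries of $x$.*

*There is also a binary encoding, whose length is a constant multiple of $N_0$, that has these properties with $1/2-\varepsilon$ in place of $1-\varepsilon$.*

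*Proof.* Take a constant-degree bipartite expander with $N_0$ vertices on each side and $\lambda^2\le\varepsilon\delta$. Split each entry $x_v$ into random additive shares on the edges at the left vertex $v$. Each right vertex stores the shares on its edges as one symbol.

The simulator needs $x_v$ only when all neighbors of $v$ have been read. Let $\sigma$ be the density of such vertices $v$, and let $\tau\ge\varepsilon$ be the density of unread right vertices. There are no edges between these two sets, so mixing gives $\sigma\tau\le\lambda\sqrt{\sigma\tau}$. Hence $\sigma\le\delta$.

For the binary version, view each symbol as a vector $s\in\mathbb F_2^h$. Replace it by a uniform string $(z_v)_{v\in\mathbb F_2^h}$ of bits satisfying $\sum_vz_vv=s$. If fewer than half of these bits are read, the unread indices span $\mathbb F_2^h$. Lemma 2.3 then answers the queries without reading $s$.

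A verifier who reads a $(1/2-\varepsilon)$ fraction of all bits reads at least half of at most a $(1-2\varepsilon)$ fraction of these strings. The first part now applies. ∎

### 7.3 PCPs for NP

**Theorem 7.3.** *Let $\varepsilon>0$. For every NP relation there is a polynomial $p$ such that, for every polynomial $N\ge p$, the relation has a binary PCP of length $N$ with $O_\varepsilon(1)$ queries that is perfectly zero knowledge against $(1/2-\varepsilon)N$ queries. Over an alphabet of size $O_\varepsilon(1)$, it has such a PCP that is perfectly zero knowledge against $(1-\varepsilon)N$ queries.*

*Proof.* Write the circuit that verifies witnesses as a system over $\mathbb F$. It has one check per gate, checks $x^2=x$ on the inputs, and a check on the output. Apply degree reduction. The resulting system $\Sigma$ has polynomial size and is satisfiable exactly when the instance has a witness.

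Apply Theorem 7.1 with $b=1$ to obtain $\Sigma^*$ with $N_0$ variables. Every set of at most $\delta N_0$ nodes then has empty shadow. The prover encodes a satisfying assignment by this reduction and then by Lemma 7.2 with $\varepsilon/2$. We choose $N_0$ so that the length is $N$ after appending $O_\varepsilon(1)$ zeros.

The verifier picks a random check of $\Sigma^*$, after padding their number to a power of two with zero checks. It recovers the variables of this check by Lemma 7.2(1) and tests it. This takes $O_\varepsilon(1)$ non-adaptive queries, and honest proofs always pass.

Every purported proof determines an assignment to $\Sigma^*$. If that assignment violates at most $\delta N_0$ checks, soundness of the reduction shows that $\Sigma$ is satisfiable. So on an instance without a witness, the test rejects with probability at least $\delta/2$. A constant number of repetitions gives error $1/2$.

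For zero knowledge, compose the two simulators. The simulator of Lemma 7.2 reads at most $\delta N_0$ variables of $\Sigma^*$. Their shadow is empty, so the simulator of the reduction never reads the assignment to $\Sigma$. The composed simulator is therefore exact and uses only the instance. It samples only from affine spaces in characteristic two, so it runs in strict polynomial time. ∎

For quasilinear length we use one further result.

**Fact 7.4** [PF26]. *Let $T(n)\ge n$ be a time-constructible polynomial. Every relation in $\mathrm{NTIME}(T)$ has a PCP given by $T\,\mathrm{polylog}\,T$ tests of constant arity on $T\,\mathrm{polylog}\,T$ bits. Honest proofs pass every test, and on instances without a witness every string fails a constant fraction of the tests. The PCP is perfectly zero knowledge against $T$ queries, with a straight-line simulator. The prover and simulator run in expected polynomial time.*

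This is their main theorem with query bound $T$, together with a bound on the number of tests. That bound comes from their last step, Dinur's amplification, whose output is a constraint list of quasilinear size.

**Corollary 7.5.** *For relations in $\mathrm{NTIME}(T)$, Theorem 7.3 holds for every polynomially bounded, efficiently computable length $N\ge T\,\mathrm{polylog}\,T$, with a prover and simulator running in expected polynomial time.*

*Proof.* Start from Fact 7.4, and repeat the list of tests until there are at least $T$ of them. Give each occurrence of a bit its own copy, and join the copies by equality tests along an expander [PY91]. Write each test as a quadratic system of constant size, and apply degree reduction.

The result has $n=T\,\mathrm{polylog}\,T$ nodes, and each honest variable depends on $O(1)$ proof bits. On an instance without a witness, every assignment violates $\Omega(T)$ checks. We can therefore choose $b=\Omega(T)$ so that at least $b$ checks are violated in that case, and so that any $b$ variables depend on at most $T$ proof bits.

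Apply Theorem 7.1 with this $b$. It permits every $N_0\ge T\,\mathrm{polylog}\,T$. Finish as in Theorem 7.3, answering the remaining queries with the simulator of Fact 7.4. ∎

To obtain Theorem 1.2, take $N=\lceil(2+\varepsilon)b\rceil+T\,\mathrm{polylog}\,T$ and apply Corollary 7.5 with a sufficiently small multiple of $\varepsilon$.

## Appendix A: Testing the Inner Code

Local testability of tensor codes is well known [BS06, Vid15]. We prove the form used in Lemma 3.1(3).

For $X\in\mathbb F^{\mathbb F_m^v}$ with $v\le u$, let $\epsilon_i$ be the fraction of lines in direction $i$ on which $X$ does not have degree less than $d$. Put $\epsilon=\sum_i\epsilon_i$.

**Claim.** *If $\epsilon\le4^{-v}/m$, then $X$ is within relative distance $4^v\epsilon$ of a polynomial of individual degrees less than $d$.*

*Proof.* For $v=1$ the hypothesis forces $\epsilon=0$. For $v>1$, put $\epsilon'=\epsilon-\epsilon_v$, and slice $X$ by its last coordinate. Call a slice *good* if its own value of $\epsilon$ is at most $2\epsilon'$. At least $m/2$ slices are good. By induction, each good slice is within distance
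$$\eta=2\cdot4^{v-1}\epsilon'\le1/(2m)$$
of a codeword $g_a$. Interpolate $d$ of these codewords to obtain a polynomial $g$.

The words $X$ and $g$ agree on all but an $\epsilon_v+d\eta$ fraction of the lines in direction $v$. On any good slice, $g$ is thus within distance $\epsilon_v+(d+1)\eta<3/4$ of $g_a$, and so equals $g_a$.

Now take a line in direction $v$ on which $X$ has degree less than $d$ but differs from $g$. The two agree at fewer than $d\le m/4$ of its points, so they differ on at least half of the good slices. Such lines form at most a $2\eta$ fraction. The distance from $X$ to $g$ is therefore at most $\epsilon_v+2\eta\le4^v\epsilon$. ∎

Suppose $|R_0|\le k/m^3$ and $\mathrm{supp}(HX)\subseteq R_0$. Then $\epsilon\le|R_0|/m^{u-1}\le m^{-2}$. By the claim, $X$ differs from a codeword in at most $h=4^um|R_0|$ positions. Define
$$\mathcal E(R_0)=\{e:\ \mathrm{supp}(He)\subseteq R_0,\ |e|\le h\}.$$

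This set is a subspace. Indeed, the sum of two of its elements is within distance $h$ of a codeword. That codeword has weight at most $3h<\frac34|P|$, so it is zero.

Let $Q(R_0)$ be the union of the supports of the elements of $\mathcal E(R_0)$. A random element of a subspace is nonzero on at least half of this union in expectation. Hence $|Q(R_0)|\le2h\le m^2|R_0|$.

The spaces $\mathcal E(R_0)$ grow with $R_0$. Setting $Q(R_0)=P$ when $|R_0|>k/m^3$ gives the required monotone map. ∎

## Appendix B: Expanding Words

We first show that $\Gamma$ has Kazhdan's property (T). The group $\mathrm{SL}_3(\mathbb F_2[z])\ltimes\mathbb F_2[z]^3$ is a lattice in $\mathrm{SL}_3(\mathbb K)\ltimes\mathbb K^3$, where $\mathbb K=\mathbb F_2((1/z))$. It therefore has property (T) [BHV08, Corollary 1.4.16 and Theorem 1.7.1].

The group $\Gamma$ contains $2r$ copies of this group, one for each of the first $r$ rows and last $r$ columns. Every element of $\Gamma$ is a product of $O(r^2)$ elements of these subgroups, since each entry of the central block is given by one commutator.

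We now use Shalom's bounded generation argument [Sha99]. A unit vector that is nearly invariant under Kazhdan sets of these subgroups is nearly invariant under the whole of each subgroup. It is then moved by less than $1$ by every element of $\Gamma$. The closed convex hull of its orbit contains a nonzero invariant vector, which proves property (T).

This gives the first assertion of Lemma 5.2. A power of the lazy walk on $S_0$ also gives a list of $O_r(1)$ words, each of length $O_r(1)$, whose average has norm at most $\lambda_0=1/4$ in every unitary representation without invariant vectors.

Next apply derandomized squaring [RV05, JMRW22]. Given a list of norm at most $\lambda_i$, place on its index set an expander with second singular value at most $\lambda_i^2$. Take the products of the pairs of words joined by edges. By vector-valued mixing, the new list has norm at most $\lambda_{i+1}=2\lambda_i^2$.

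After $i$ steps, the norm is at most $2^{-2^i}$ and the words have length $O_r(2^i)$. The list has size at most $O_r(1)\cdot2^{\kappa_12^i}$, where $\kappa_1\ge1$ is absolute.

Take the largest $i$ for which this size bound is at most $\sqrt n$. For $n\ge n_0(r)$, the norm is then at most $n^{-1/(8\kappa_1)}$. Repeat the list as often as fits into $n$ entries, and fill the remainder with the identity. This adds at most $n^{-1/2}$ to the norm, so $\xi=1/(20\kappa_1)$ suffices.

The operators in Lemma 5.2 are this average, or its adjoint, in the left and right regular representations. ∎

## References

- [AEL95] N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
- [BCFGRS17] E. Ben-Sasson, A. Chiesa, M. Forbes, A. Gabizon, M. Riabzev, N. Spooner. Zero knowledge protocols from succinct constraint detection. TCC 2017.
- [Ben64] V. Beneš. Optimal rearrangeable multistage connecting networks. Bell Syst. Tech. J., 1964.
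- [BGG22] T. Bergamaschi, L. Golowich, S. Gunn. Approaching the quantum Singleton bound with approximate error correction. arXiv:2212.09935.
- [BGV26] N. Breuckmann, L. Golowich, U. Vazirani. Fault-tolerant quantum computation with adversarial errors. arXiv:2608.16857.
- [BHV08] B. Bekka, P. de la Harpe, A. Valette. *Kazhdan's Property (T)*. Cambridge, 2008.
- [BJMST24] T. Bergamaschi, F. G. Jeronimo, T. Mittal, S. Srivastava, M. Tulsiani. List decodable quantum LDPC codes. arXiv:2411.04306.
- [BMV25] M. Bafna, D. Minzer, N. Vyas. Quasi-linear size PCPs with small soundness from HDX. STOC 2025.
- [BNZ26] M. Bafna, Q. Nguyen, T. Zhang. Gap amplification for local Hamiltonians with combinatorial soundness. arXiv:2610.04952.
- [Bra87] G. Bracha. An O(log n) expected rounds randomized Byzantine generals protocol. JACM, 1987.
- [BS06] E. Ben-Sasson, M. Sudan. Robust locally testable codes and products of codes. Random Struct. Algorithms, 2006.
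- [BV26] M. Bafna, N. Vyas. Preprint, 2026; cited as described in [PF26].
- [Cor07] Y. de Cornulier. Finitely presentable, non-Hopfian groups with Kazhdan's property (T) and infinite outer automorphism group. Proc. AMS, 2007.
- [DELLM22] I. Dinur, S. Evra, R. Livne, A. Lubotzky, S. Mozes. Locally testable codes with constant rate, distance, and locality. STOC 2022.
- [Din07] I. Dinur. The PCP theorem by gap amplification. JACM, 2007.
- [FY92] M. Franklin, M. Yung. Communication complexity of secure computation. STOC 1992.
- [GOS25] T. Gur, J. O'Connor, N. Spooner. A zero-knowledge PCP theorem. STOC 2025.
- [IKOS07] Y. Ishai, E. Kushilevitz, R. Ostrovsky, A. Sahai. Zero-knowledge from secure multiparty computation. STOC 2007.
- [ISVW13] Y. Ishai, A. Sahai, M. Viderman, M. Weiss. Zero knowledge LTCs and their applications. RANDOM 2013.
- [JMRW22] F. G. Jeronimo, T. Mittal, S. Roy, A. Wigderson. Almost Ramanujan expanders from arbitrary expanders via operator amplification. FOCS 2022.
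- [KPT97] J. Kilian, E. Petrank, G. Tardos. Probabilistically checkable proofs with zero knowledge. STOC 1997.
- [LR99] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. JACM, 1999.
- [PF26] I. Park, C. Fan. Zero knowledge for free up to linear query bounds: quasilinear-size constant-query zero-knowledge PCPs. arXiv:2610.29066.
- [PK22] P. Panteleev, G. Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. STOC 2022.
- [PY91] C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. JCSS, 1991.
- [Rag88] P. Raghavan. Probabilistic construction of deterministic algorithms. JCSS, 1988.
- [RV05] E. Rozenman, S. Vadhan. Derandomized squaring of graphs. RANDOM 2005.
- [Sha99] Y. Shalom. Bounded generation and Kazhdan's property (T). Publ. Math. IHÉS, 1999.
- [Vid15] M. Viderman. A combination of testability and decodability by tensor products. Random Struct. Algorithms, 2015.
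- [ZOGS26] Zeilberger, O'Connor, Gur, Spooner. Preprint, 2026; cited as described in [PF26].
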